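\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, mathrsfs, enumerate, hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathscr{O}}
\newcommand{\cM}{\mathscr{M}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Can}{C^{\mathrm{an}}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Rationally connected varieties over semi-global fields]{Rationally connected varieties\\ over semi-global fields}
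\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of a curve over a complete discretely valued field, and let $X$ be a smooth projective separably rationally connected $F$-variety. We prove that $R$-equivalence is the only obstruction to the local-global principle and to weak approximation for $X$, with respect to the points of the Berkovich curve: local points can be patched to a rational point as soon as they are $R$-equivalent on the overlaps. No group is assumed to act on $X$.

It follows that a form over the function field of a $p$-adic curve is isotropic if the number of variables exceeds a bound depending only on the degree. We also show that the obstruction cannot be expressed through zero-cycles or unramified cohomology. For this we exhibit a geometrically rational, universally $\CH_0$-trivial fivefold which has points everywhere locally but has no rational point.
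\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a complete discretely valued field with uniformizer $t$, and let $C$ be a smooth projective geometrically connected curve over $k$. The function field $F = k(C)$ is called \emph{semi-global}; the basic examples are $\QQ_p(z)$ and $\CC((t))(z)$. Our subject is the passage from local to global points on a rationally connected $F$-variety. Over a number field, Colliot-Th\'el\`ene \cite{ct} has conjectured that this passage is governed by the Brauer--Manin obstruction. We determine what governs it over $F$.

We begin by fixing the terminology.

A point $x$ of the Berkovich curve $\Can$ is either a closed point of $C$, in which case we call it \emph{rigid}, or an absolute value on $F$ extending that of $k$. We write $F_x$ for the completion of $F$ at the corresponding discrete valuation or absolute value. A non-rigid point is of \emph{type $3$} if its value group has rational rank $2$. If $U \subseteq \Can$ is open and connected, $\cM(U)$ denotes the field of meromorphic functions on $U$. Thus $F \subseteq \cM(U) \subseteq F_x$ for every $x \in U$.

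Let $X$ be a proper variety over a field $L$. Recall that \emph{$R$-equivalence} is the equivalence relation on $X(L)$ generated by $f(0) \sim f(\infty)$, where $f$ ranges over the $L$-morphisms $\PP^1 \to X$.

Local-global principles over $F$ are usually proved by the patching method of Harbater, Hartmann and Krashen \cite{hhk}. In the form given to it by Mehmeti, their theorem reads as follows.

\begin{theorem}[\cite{hhk, mehmeti}] \label{thm.hhk}
Let $X$ be a smooth $F$-variety with an action of a connected linear algebraic group $G$ which is rational over $F$. Suppose that $G(L)$ is transitive on $X(L)$ for every field extension $L/F$. If $X(F_x) \neq \emptyset$ for all $x \in \Can$, then $X(F) \neq \emptyset$.
\end{theorem}

For groups which are not rational the conclusion can fail. Colliot-Th\'el\`ene, Parimala and Suresh \cite{cps2} found counterexamples among torsors under tori, using reciprocity laws for unramified cohomology; see \cite{hs, tian} for related cohomological obstructions. For tori and reductive groups, the obstruction to patching has since been described through $R$-equivalence on the group by Colliot-Th\'el\`ene, Harbater, Hartmann, Krashen, Parimala and Suresh \cite{six1, six2} and by Gille and Parimala \cite{gp}. All of these descriptions rest on factoring an element of an algebraic group, so they concern homogeneous spaces.

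Our main result dispenses with the group. By an \emph{$R$-compatible system} on a proper $F$-variety $X$ we mean a covering of $\Can$ by connected open sets $U_i$, together with points $P_i \in X(\cM(U_i))$, such that $P_i$ and $P_j$ are $R$-equivalent in $X(F_x)$ for every point $x \in U_i \cap U_j$ of type $3$.

\begin{theorem} \label{thm.main}
Let $X$ be a smooth projective separably rationally connected variety over $F$. Then $X(F) \neq \emptyset$ if and only if $X$ has an $R$-compatible system.

More precisely, let $(U_i, P_i)$ be an $R$-compatible system, and let $x_1, \dots, x_\nu$ be distinct points of $\Can$. For each $l$ choose an index $i_l$ with $x_l \in U_{i_l}$ and a neighborhood $\Omega_l$ of $P_{i_l}$ in $X(F_{x_l})$. Then there is a point $P \in X(F)$ such that
\begin{enumerate}[\upshape (a)]
\item for every $x \in \Can$, the point $P$ is $R$-equivalent in $X(F_x)$ to some $P_i$ with $x \in U_i$, and
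\item $P \in \Omega_l$ for $l = 1, \dots, \nu$.
\end{enumerate}
\end{theorem}

There is no restriction here on the characteristic of $k$ or on its residue field. We give two further results. The first is an application to hypersurfaces, which in general have no group of symmetries to patch with.

\begin{theorem} \label{thm.forms}
For all $d, r \geq 1$ there is an integer $N(d, r)$ with the following property. Let $p$ be any prime and $F$ the function field of a curve over a finite extension of $\QQ_p$. Then any $r$ forms over $F$, of degrees between $1$ and $d$ and in more than $N(d, r)$ variables, have a common non-trivial zero.
\end{theorem}

For quadratic forms this is known, with the sharp bound $N(2,1) = 8$; see \cite{ps, hhk, leep}. We know of no earlier bound for $d \geq 3$.

The second result shows that the obstruction in Theorem~\ref{thm.main} is not of Brauer--Manin type. Recall that $X$ is \emph{universally $\CH_0$-trivial} if $\deg \colon \CH_0(X_L) \to \ZZ$ is an isomorphism for every field extension $L/F$. Over a number field, Colliot-Th\'el\`ene's conjecture predicts the Hasse principle for rationally connected varieties with this property.

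\begin{theorem} \label{thm.example}
Assume that $k$ has characteristic $0$, and let $F = k(z)$. There is a smooth projective fivefold $X$ over $F$ such that
\begin{enumerate}[\upshape (a)]
\item $X$ becomes rational over $F(\sqrt{z})$ and over $F(\sqrt[3]{z})$, and is universally $\CH_0$-trivial,
\item $X(F_x) \neq \emptyset$ for every $x \in \Can$, and
\item $X(F) = \emptyset$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm.main} is proved in Sections~\ref{sect.prelim} and~\ref{sect.proof}. The geometric input is Koll\'ar's theorem that $R$-equivalent points over a large field lie on a very free rational curve \cite{kollar}. Successive approximation enters as in \cite{hhk, mehmeti}. The use of $R$-equivalence to modify sections of a rationally connected fibration also appears in the work of Roth and Starr on weak approximation over complex function fields \cite{rs}. Section~\ref{sect.cor} contains the first consequences of Theorem~\ref{thm.main}. Theorems~\ref{thm.forms} and~\ref{thm.example} are proved in Sections~\ref{sect.forms} and~\ref{sect.example}.

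\section{Analytic families of points and of rational curves}
\label{sect.prelim}

We will use the following standard facts on the compact connected Hausdorff space $\Can$; see \cite[Chapters 2 and 3]{berk90} and \cite[Section 2]{berk93}. Affinoid domains are not assumed to be strict. We call a real number $r > 0$ \emph{irrational} if $r \notin |t|^{\QQ}$.

\begin{enumerate}[(B1)]
\item If $V \subset \Can$ is an affinoid domain, then $\cO(V)$ is a Banach algebra for the supremum norm $\|\cdot\|$. We denote its closed unit ball by $\cO(V)^{\circ}$. If $V$ is connected, then $\cO(V)$ is an integral domain, with fraction field $\cM(V)$, and a non-zero element of $\cO(V)$ has finitely many zeros, all of them rigid. Every point has a basis of connected affinoid neighborhoods.

\item The field $\cM_x$ of germs of meromorphic functions at $x$ is henselian, with completion $F_x$ \cite[Theorems 2.1.5 and 2.3.3]{berk93}. In particular, it is separably closed in $F_x$. Using \'etale coordinates, one deduces that $Y(\cM_x)$ is dense in $Y(F_x)$ for every smooth $\cM_x$-scheme $Y$.

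\item A non-constant $u \in F$ defines a finite flat map $C \to \PP^1$. Hence $\{|u| \leq r\}$, $\{|u| \geq r\}$ and finite intersections of such sets are affinoid domains. Finite intersections of sets $\{|u| < r\}$ form a basis of the topology. If $r$ is irrational, then $\{|u| = r\}$ is a finite set of points $b$ of type $3$, and each $\{b\}$ is an affinoid domain with $\cO(\{b\}) = F_b$.

\item If an affinoid domain is the union of two affinoid domains $V'$ and $V''$, then the difference map $\cO(V') \oplus \cO(V'') \to \cO(V' \cap V'')$ is surjective. This is part of Tate's acyclicity theorem.

\item Suppose $\Can$ is covered by finitely many affinoid domains. Meromorphic functions on them which agree on the overlaps come from an element of $F$. Indeed, they define an analytic section of $\cO_C(\Delta)$ for a large enough divisor $\Delta$, and this section is algebraic by GAGA.
\end{enumerate}

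Our first lemma is a form of the implicit function theorem. The factor $g$ takes care of the points of $V$ where the data degenerate.

\begin{lemma} \label{lem.implicit}
Let $V$ be a connected affinoid domain, $Y$ an affine scheme over $\cM(V)$, and $\psi \colon Y \to \AA^n$ an \'etale morphism. Let $y \in Y(\cM(V))$ be a point with $\psi(y) = 0$. Then there exist
\begin{itemize}
\item a non-zero $g \in \cO(V)$,
\item a closed embedding of $Y$ in an affine space, taking $y$ to the origin,
\item a vector $h$ of power series in $\cO(V)^{\circ}[[T_1, \dots, T_n]]$ with $h(0) = 0$,
\end{itemize}
such that
\[
h(\xi) \in Y(\cM(W)) \quad \text{and} \quad \psi(h(\xi)) = g\xi
\]
for every connected affinoid domain $W \subseteq V$ and every $\xi \in \cO(W)^n$ with $\|\xi\| < 1$.
\end{lemma}

\begin{proof}
By \cite[Tag 00U9]{stacks} we can write
\[
Y = \spec \cM(V)[T_1, \dots, T_n, Z_1, \dots, Z_m]/(f_1, \dots, f_m),
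\]
where $\psi = (T_1, \dots, T_n)$ and the matrix $(\partial f_i/\partial Z_j)$ is invertible on $Y$. Translate the $Z_j$ so that $y$ is the origin. After replacing the $f_i$ by linear combinations, the equations take the form
\[
Z = \lambda(T) + q(T, Z),
\]
where $\lambda$ is linear and $q$ has only terms of degree $\geq 2$. Choose a non-zero $a \in \cO(V)^{\circ}$ whose product with each coefficient of $\lambda$ and $q$ lies in $\cO(V)^{\circ}$. Substituting $(a^2 T, aZ)$ for $(T, Z)$ and dividing by $a$, we obtain the system
\[
Z = a \lambda(T) + a^{-1} q(a^2 T, aZ),
\]
whose coefficients lie in $\cO(V)^{\circ}$. Solving it degree by degree gives a solution $Z(T)$ with coefficients in $\cO(V)^{\circ}$ and with $Z(0) = 0$. Take $g = a^2$ and $h = (a^2 T, aZ(T))$. These series converge at $\xi$ whenever $\|\xi\| < 1$.
\end{proof}

From now until the end of Section~\ref{sect.proof}, $X$ is a smooth projective separably rationally connected $F$-variety of dimension $n$.

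\begin{lemma} \label{lem.curves}
Let $x \in \Can$, and let $P, Q \in X(\cM_x)$ be $R$-equivalent in $X(F_x)$. Then there exist an affine $\cM_x$-scheme $Y$, a point $y \in Y(\cM_x)$ and a morphism $\gamma \colon Y \times \PP^1 \to X_{\cM_x}$ such that
\[
(\gamma_0, \gamma_\infty) \colon Y \longrightarrow (X \times X)_{\cM_x}
\]
is \'etale and takes $y$ to $(P, Q)$. Here $\gamma_s = \gamma(\,\cdot\,, s)$.
\end{lemma}

\begin{proof}
Let $H \subseteq \Hom(\PP^1, X_{\cM_x})$ be the open subscheme of morphisms $f$ such that $f^* T_X$ is ample. For such $f$ we have $H^1(\PP^1, f^*T_X(-2)) = 0$. Hence evaluation at $0$ and $\infty$ is a smooth morphism $H \to (X \times X)_{\cM_x}$; see \cite[II.3.5]{kollar-book}.

We now use \cite[Theorem 23]{kollar}. It implies that on a smooth projective separably rationally connected variety of dimension $\geq 3$ over a large field, two distinct $R$-equivalent points lie on a smooth rational curve along which the tangent bundle is ample. The complete field $F_x$ is large. Apply the theorem to $(P, a)$ and $(Q, a')$ on $X \times \PP^3$, where $a \neq a'$, and project to $X$. This shows that the fiber of $H$ over $(P, Q)$ has an $F_x$-point. The fiber is smooth, so by (B2) it has an $\cM_x$-point $y$. For $Y$ we take a small affine slice of $H$ through $y$, transversal to the fiber.
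\end{proof}

\section{Proof of Theorem~\ref{thm.main}}
\label{sect.proof}

An $F$-point gives an $R$-compatible system with a single open set. So it is enough to prove the second assertion of the theorem, and we fix the data $(U_i, P_i)$, $x_l$, $i_l$ and $\Omega_l$ occurring there.

The plan is to cut $\Can$ into pieces separated by thin collars. On each piece we use a small deformation of one of the $P_i$. On each collar we pass from one local point to the next along a rational curve.

By a \emph{chart} we mean the following data:
\begin{itemize}
\item a connected affinoid domain $D$ contained in some $U_i$, and the restriction $Q \in X(\cM(D))$ of $P_i$;
\item an \'etale morphism $\phi$ from a Zariski neighborhood of $Q$ in $X_{\cM(D)}$ to $\AA^n$;
\item a point $Q[\xi] \in X(\cM(W))$ for every connected affinoid domain $W \subseteq D$ and every $\xi \in \cO(W)^n$ with $\|\xi\| < 1$, compatibly with restriction to smaller $W$.
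\end{itemize}
We require that
\begin{enumerate}[(i)]
\item $Q[0] = Q$ and $\phi(Q[\xi]) = \xi$, and when $W = \{b\}$ is a point of type $3$, the point $Q[\xi] \in X(F_b)$ depends continuously on $\xi$;
\item $Q[\xi]$ is $R$-equivalent to $Q$ over $\cM(W)$;
\item $Q[\xi] \in \Omega_l$ whenever $x_l \in W$.
\end{enumerate}

\begin{lemma} \label{lem.chart}
Every $x \in \Can$ lies in the interior of the domain of a chart.
\end{lemma}

\begin{proof}
Choose $i$ with $x \in U_i$, taking $i = i_l$ if $x = x_l$, and set $Q = P_i$. Apply Lemma~\ref{lem.curves} to the pair $(Q, Q)$. The scheme $Y' = \gamma_\infty^{-1}(Q)$ is \'etale over $X_{\cM_x}$ via $\gamma_0$. Let $\phi_0$ be a system of \'etale coordinates vanishing at $Q$, and shrink $Y'$ to an affine neighborhood of $y$ on which $\phi_0 \circ \gamma_0$ is defined. All of this is defined over $\cM(D)$ for some connected affinoid neighborhood $D \subseteq U_i$ of $x$. We may assume that $D$ contains no $x_l$ other than possibly $x$ itself.

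Apply Lemma~\ref{lem.implicit} to $\phi_0 \circ \gamma_0 \colon Y' \to \AA^n$. For a non-zero $g' \in \cO(D)^{\circ}$, set
\[
\phi = \phi_0/(gg'), \qquad Q[\xi] = \gamma_0\bigl(h(g'\xi)\bigr).
\]
Then (i) is clear. The curve $\gamma(h(g'\xi), \,\cdot\,)$ joins $Q[\xi]$ to $Q$, which gives (ii).

Condition (iii) is vacuous unless $x = x_l$. Note that the entries of $h(g'\xi)$ lie in $g'\cO(W)^{\circ}$. If $x$ is not rigid, take for $g'$ a high power of $t$. If $x$ is rigid, take a function vanishing to high order at $x$. In either case $h(g'\xi)$ lies in a prescribed neighborhood of $y$ in $Y'(F_x)$, for all $W \ni x$ and all $\xi$. This gives (iii).
\end{proof}

\begin{lemma} \label{lem.cells}
There are non-constant $u_1, \dots, u_m \in F$ and irrational $r_1, \dots, r_m$, where $m \geq 1$, with the following properties.
\begin{enumerate}[\upshape (a)]
\item The finite sets $S_j = \{|u_j| = r_j\}$ are pairwise disjoint and contain none of the $x_l$.
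\item For every $\eps \in \{-, +\}^m$, the cell
\[
Z_\eps = \bigl\{\, |u_j| \leq r_j \text{ if } \eps_j = -, \quad |u_j| \geq r_j \text{ if } \eps_j = + \,\bigr\}
\]
is contained in the interior of the domain of a chart.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem.chart}, (B3) and compactness, there are non-constant functions $u_1, \dots, u_m$, positive numbers $r_j' < r_j''$, and a collection of subsets $J \subseteq \{1, \dots, m\}$ such that the sets $\{|u_j| < r_j' \text{ for } j \in J\}$ cover $\Can$, and each of the larger open sets $\{|u_j| < r_j'' \text{ for } j \in J\}$ lies in the domain of a chart. Here $m \geq 1$, since $\Can$ is not affinoid.

Choose irrational numbers $r_j \in (r_j', r_j'')$ one after another. At each step, avoid the finitely many values taken by $|u_j|$ on $S_1 \cup \dots \cup S_{j-1} \cup \{x_1, \dots, x_\nu\}$. Then (a) holds.

For (b) we may assume that $Z_\eps$ contains a point $x$. For some $J$ in the collection, $|u_j(x)| < r_j$ for all $j \in J$. This forces $\eps_j = -$ for all $j \in J$. Hence $Z_\eps \subseteq \{|u_j| < r_j'' \text{ for } j \in J\}$.
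\end{proof}

For each $\eps$ fix a chart $(D_\eps, Q_\eps, \phi_\eps)$ as in (b). Put $S = S_1 \cup \dots \cup S_m$. A point $x \in S_j$ lies in exactly two cells. Their indices $\eps^-(x)$ and $\eps^+(x)$ differ only in the $j$th place, where they are $-$ and $+$, respectively. We denote the two corresponding charts by $(D_x^{\pm}, Q_x^{\pm}, \phi_x^{\pm})$.

\subsection*{The connecting curves}
Let $x \in S$. Since $x$ is of type $3$, the points $Q_x^-$ and $Q_x^+$ are $R$-equivalent in $X(F_x)$. Apply Lemma~\ref{lem.curves} to them. Then, after shrinking $Y$ around $y$, apply Lemma~\ref{lem.implicit} to the \'etale morphism
\[
(\phi_x^- \circ \gamma_0, \ \phi_x^+ \circ \gamma_\infty) \colon Y \longrightarrow \AA^{2n}
\]
over a connected affinoid neighborhood $N_x \subseteq D_x^- \cap D_x^+$ of $x$. The point $x$ is not rigid, so after shrinking $N_x$ we may assume that the resulting function $g$ is a unit on $N_x$.

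Let $W \subseteq N_x$ be a connected affinoid domain, and let $\alpha = (\alpha^-, \alpha^+) \in \cO(W)^{2n}$ satisfy $\|\alpha\| < \|g^{-1}\|_{N_x}^{-1}$. We obtain a morphism
\[
\Gamma_x[\alpha] = \gamma\bigl(h(\alpha/g), \,\cdot\,\bigr) \colon \PP^1 \longrightarrow X
\]
over $\cM(W)$, compatible with restriction, such that
\begin{equation} \label{e.ends}
\phi_x^-\bigl(\Gamma_x[\alpha](0)\bigr) = \alpha^-, \qquad \phi_x^+\bigl(\Gamma_x[\alpha](\infty)\bigr) = \alpha^+ .
\end{equation}
The curve $\Gamma_x[0]$ takes $0$ to $Q_x^-$ and $\infty$ to $Q_x^+$. We shrink the $N_x$ so that they are pairwise disjoint and contain none of the $x_l$.

\subsection*{The collars}
By compactness, we can choose irrational numbers $r_j^- < r_j < r_j^+$ so close to $r_j$ that $\{r_j^- \leq |u_j| \leq r_j^+\}$ is contained in the union of the interiors of the $N_x$ with $x \in S_j$. Then
\[
\{r_j^- \leq |u_j| \leq r_j^+\} = \bigsqcup_{x \in S_j} A_x, \qquad x \in A_x \subseteq N_x .
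\]
The left-hand side is finite and flat over an annulus, so each of its connected components maps onto that annulus, and therefore meets $S_j$. Hence each $A_x$ is a connected affinoid domain. For the same reason the finite sets
\[
B_x^{\pm} = A_x \cap \{|u_j| = r_j^{\pm}\}
\]
are non-empty. Define affinoid domains $W_\eps \subseteq Z_\eps \subseteq V_\eps$, possibly empty or disconnected, by
\begin{align*}
W_\eps &= \bigl\{\, |u_j| \leq r_j^- \text{ if } \eps_j = -, \quad |u_j| \geq r_j^+ \text{ if } \eps_j = + \,\bigr\}, \\
V_\eps &= \bigl\{\, |u_j| \leq r_j^+ \text{ if } \eps_j = -, \quad |u_j| \geq r_j^- \text{ if } \eps_j = + \,\bigr\}.
\end{align*}
The $W_\eps$ are pairwise disjoint, so are the $A_x$, and together they cover $\Can$.

Let $x \in S_j$ and $j' \neq j$. The set $A_x$ is connected and does not meet $\{r_{j'}^- \leq |u_{j'}| \leq r_{j'}^+\}$, so all of it lies on the same side of this set as $x$ does. It follows that $A_x$ is contained in $V_\eps$ if $\eps = \eps^{\pm}(x)$, and is disjoint from $V_\eps$ otherwise. Thus
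\begin{equation} \label{e.cover}
A_x \cap W_{\eps^{\pm}(x)} = B_x^{\pm}, \qquad V_\eps = W_\eps \cup \bigsqcup_{x \in S \cap Z_\eps} A_x .
\end{equation}

Consider the $k$-Banach spaces
\[
E = \bigoplus_{\eps} \cO(W_\eps)^n \oplus \bigoplus_{x \in S} \cO(A_x)^{2n}, \qquad
E' = \bigoplus_{x \in S} \ \bigoplus_{b \in B_x^- \cup B_x^+} F_b^{\,n},
\]
with the maximum norms. We write elements of $E$ as $e = (\xi_\eps; \alpha_x^-, \alpha_x^+)$. Define a bounded linear map $\Lambda \colon E \to E'$ by
\[
\Lambda(e)_b = \xi_{\eps^{\pm}(x)}(b) - \alpha_x^{\pm}(b) \qquad \text{for } b \in B_x^{\pm}.
\]

\begin{lemma} \label{lem.linear}
There is a constant $c > 0$ such that every $e' \in E'$ is of the form $\Lambda(e)$ with $\|e\| \leq c\|e'\|$.
\end{lemma}

\begin{proof}
Assign the unknown $\alpha_x^{\pm}$ and the points of $B_x^{\pm}$ to the index $\eps^{\pm}(x)$. This decomposes $\Lambda$ as a direct sum over $\eps$. By~\eqref{e.cover}, the summand with index $\eps$ consists of $n$ copies of the difference map in (B4) for the affinoid domain $V_\eps$. So $\Lambda$ is surjective, and the open mapping theorem applies.
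\end{proof}

\subsection*{The matching equations}
Since $|t|^{\QQ}$ is dense in the positive reals, for each $j$ there is a function $w_j = u_j^{a}\, t^{a'}$, with $a, a' \in \ZZ$ and $a > 0$, such that
\[
|w_j| < 1 \ \text{ on } \{|u_j| = r_j^-\}, \qquad |w_j| > 1 \ \text{ on } \{|u_j| = r_j^+\}.
\]
Given a small $e \in E$ and an integer $N \geq 1$, consider the local points
\begin{equation} \label{e.candidates}
\begin{aligned}
&Q_\eps[\xi_\eps] && \text{on each connected component of } W_\eps, \\
&\Gamma_x[\alpha_x](w_j^N) && \text{on } A_x, \text{ for } x \in S_j .
\end{aligned}
\end{equation}

\begin{proposition} \label{prop.match}
For $N$ large enough, $e$ can be chosen so that the points~\eqref{e.candidates} agree in $X(F_b)$ for every $x \in S$ and every $b \in B_x^- \cup B_x^+$. Moreover, $\Gamma_x[\alpha_x](0) = Q_x^-[\alpha_x^-]$ for every $x \in S$.
\end{proposition}

\begin{proof}
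Let $b \in B_x^-$. The map $(\sigma, \alpha) \mapsto \Gamma_x[\alpha](\sigma)$ is analytic near the origin of $F_b^{1 + 2n}$, and takes the origin to $Q_x^-$. By~\eqref{e.ends},
\[
\phi_x^-\bigl(\Gamma_x[\alpha](\sigma)\bigr) = \alpha^- + \sigma\, G_b(\sigma, \alpha)
\]
for a vector $G_b$ of convergent power series over $F_b$. The \'etale map $\phi_x^-$ is injective on a neighborhood of $Q_x^-$ in $X(F_b)$. By (i), there is therefore a $\delta > 0$ such that, for all $\sigma \in F_b$, $\alpha \in F_b^{2n}$ and $\xi \in F_b^n$ of norm $\leq \delta$,
\begin{equation} \label{e.minus}
Q_x^-[\xi] = \Gamma_x[\alpha](\sigma) \quad \Longleftrightarrow \quad \xi - \alpha^- = \sigma\, G_b(\sigma, \alpha).
\end{equation}
For $b \in B_x^+$ we find in the same way $G_b$ and $\delta$ such that
\begin{equation} \label{e.plus}
Q_x^+[\xi] = \Gamma_x[\alpha](1/\sigma) \quad \Longleftrightarrow \quad \xi - \alpha^+ = \sigma\, G_b(\sigma, \alpha).
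\end{equation}
There are finitely many $b$, so we may use one $\delta$ for all of them. We take it so small that the points~\eqref{e.candidates} are defined for $\|e\| \leq \delta$, and that for some constant $M$
\[
|G_b(\sigma, \alpha)| \leq M, \qquad |G_b(\sigma, \alpha) - G_b(\sigma, \alpha')| \leq M |\alpha - \alpha'|
\]
whenever $|\sigma|, |\alpha|, |\alpha'| \leq \delta$. The constants $c$, $\delta$ and $M$ do not depend on $N$.

For $x \in S_j$, set $\sigma_b = w_j(b)^{N}$ if $b \in B_x^-$, and $\sigma_b = w_j(b)^{-N}$ if $b \in B_x^+$. Then $\theta = \max_b |\sigma_b|$ tends to $0$ as $N \to \infty$. Fix $N$ such that
\[
\theta \leq \delta, \qquad cM\theta \leq \delta, \qquad cM\theta < 1 .
\]
For $\|e\| \leq \delta$, define $\Theta(e) \in E'$ by $\Theta(e)_b = \sigma_b\, G_b(\sigma_b, \alpha_x(b))$. By~\eqref{e.minus} and~\eqref{e.plus}, the points~\eqref{e.candidates} agree at all $b$ if and only if $\Lambda(e) = \Theta(e)$. We have
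\[
\|\Theta(e)\| \leq M\theta, \qquad \|\Theta(e) - \Theta(\tilde e)\| \leq M\theta\, \|e - \tilde e\| .
\]

Put $e_0 = 0$. By Lemma~\ref{lem.linear} there is an $e_1$ with $\Lambda(e_1) = \Theta(e_0)$ and $\|e_1\| \leq cM\theta$. Applying the lemma to $\Theta(e_i) - \Theta(e_{i-1})$, we find inductively elements $e_{i+1}$ with
\[
\Lambda(e_{i+1}) = \Theta(e_i), \qquad \|e_{i+1} - e_i\| \leq (cM\theta)^{i+1} .
\]
By the ultrametric inequality all $e_i$ have norm $\leq \delta$. They converge to a solution $e$ of $\Lambda(e) = \Theta(e)$.

The last assertion is an equality in $X(\cM(A_x))$, so it may be checked in $X(F_b)$ for one $b \in B_x^-$. There it is the case $\sigma = 0$ of~\eqref{e.minus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Take $N$ and $e$ as in Proposition~\ref{prop.match}. The $A_x$ and the connected components of the $W_\eps$ form a finite covering of $\Can$ by connected affinoid domains. The points~\eqref{e.candidates} agree on the overlaps. Since $\Can$ is connected, they all have the same image in the underlying topological space of $X$, so they all lie in one affine open subset of $X$. Applying (B5) to their affine coordinates, we see that they come from a point $P \in X(F)$.

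On each component of $W_\eps$ the point $P$ is $R$-equivalent to $Q_\eps$, by (ii). On $A_x$ we have
\[
P = \Gamma_x[\alpha_x](w_j^N) \sim \Gamma_x[\alpha_x](0) = Q_x^-[\alpha_x^-] \sim Q_x^- .
\]
This proves (a). Each $x_l$ lies in some $W_\eps$, so (b) follows from (iii).
\end{proof}

\begin{remark}
If one tries to glue two nearby local points directly, the linearized problem has a cokernel, namely $H^1$ of a vector bundle on the complete curve $C$. In our construction the two ends of $\Gamma_x$ move independently of each other. This is why $\Lambda$ splits into problems on the affinoid domains $V_\eps$, where there is no cohomology.
\end{remark}

\section{A local-global principle and first examples}
\label{sect.cor}

\begin{corollary} \label{cor.hasse}
Let $X$ be a smooth projective separably rationally connected $F$-variety such that $X(F_x) \neq \emptyset$ for every $x \in \Can$. Suppose that $X(F_x)$ is a single $R$-equivalence class for every $x$ of type $3$. Then $X(F)$ is non-empty and dense in $\prod_{x \in \Can} X(F_x)$.
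\end{corollary}

\begin{proof}
Let $x_1, \dots, x_\nu$ be distinct points, and let $\Omega_l \subseteq X(F_{x_l})$ be non-empty open sets. By (B2) we can choose $P_x \in X(\cM_x)$ for every $x$, with $P_{x_l} \in \Omega_l$. Each $P_x$ is defined on a connected open neighborhood $U_x$ of $x$. By assumption $(U_x, P_x)$ is an $R$-compatible system, and Theorem~\ref{thm.main} applies.
\end{proof}

\begin{example}
Suppose that $k$ has characteristic $0$. Then $R$-equivalence is trivial on a smooth projective rational variety over any extension of $k$; see \cite{cts}. So the local-global principle holds for every smooth projective geometrically rational variety which becomes rational over each field where it has a point.

Projective homogeneous varieties have this property; for them, compare \cite{gp}. By Kuznetsov and Prokhorov \cite{kp}, so do smooth Fano threefolds of geometric Picard rank $1$, index $1$ and genus $7$ or $12$. In general these have finite automorphism groups, and Theorem~\ref{thm.hhk} says nothing about them.
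\end{example}

\begin{remark}
Our hypotheses involve all points of $\Can$, as in Theorem~\ref{thm.hhk}. The conjectures of \cite{cps1} concern discrete valuations alone. We make no claim about that smaller set of places.
\end{remark}

\section{Forms over $p$-adic function fields}
\label{sect.forms}

In this section $k$ is a finite extension of $\QQ_p$. For a field $L$, let $\delta_d(L)$ be the supremum of the number of variables of an anisotropic diagonal form of degree $d$ over $L$. We will use Brauer's theorem \cite{brauer} in the following form. \emph{If $\delta_2(L), \dots, \delta_d(L)$ are at most $\Delta$, then any $r$ forms over $L$ of degrees between $1$ and $d$ have a common non-trivial zero, provided that the number of variables exceeds a bound depending only on $d$, $r$ and $\Delta$.}

The next lemma extends a theorem of Birch on $p$-adic fields \cite{birch}, and like Birch we argue by contracting blocks of variables.

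\begin{lemma} \label{lem.diagonal}
The number $\delta_d(F_x)$ is bounded in terms of $d$ alone, independently of $p$, $F$ and $x \in \Can$.
\end{lemma}

\begin{proof}
Suppose first that $x$ is not rigid, and put $L = F_x$. Write $d = qe$, where $q$ is a power of $p$ and $p \nmid e$.

The value group of $L$ has rational rank $\leq 2$, so it has at most $e^2$ classes modulo $e$th powers. The residue field has transcendence degree $\leq 1$ over $\FF_p$, so it is a $C_2$ field. Consider a diagonal form of degree $e$ in $n_0 = e^4 + 1$ variables with non-zero coefficients. After scaling the form and the variables, $e^2 + 1$ of its coefficients are units. The reduction of the corresponding subform has a non-trivial zero, which is non-singular and lifts by Hensel's lemma. Thus $\delta_e(L) < n_0$. This settles the case $q = 1$, so we may assume that $p \mid d$.

It also follows that any $r$ diagonal forms of degree $e$ in $n_0^r$ variables have a common non-trivial zero over $L$. Indeed, divide the variables into blocks of size $n_0$, and choose a non-trivial zero of the first form in each block. On the span of these vectors the first form vanishes and the others are diagonal, so we can use induction on $r$.

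\smallskip
\emph{Claim.} Let $n_1 = d^2 n_0^{q^2}$. For any $a_1, \dots, a_{n_1} \in L^*$ there is a non-zero $y \in L^{n_1}$ such that
\begin{equation} \label{e.gain}
\Bigl| \sum_i a_i y_i^d \Bigr| \leq |p| \cdot \max_i |a_i y_i^d| .
\end{equation}

Since $F$ is dense in $L$ and $L^{*d}$ is open, we may assume that $a_i \in F^*$. Choose a regular projective model of $C$ over the ring of integers of $k$, on which the divisors of the $a_i$ are supported on a strict normal crossings divisor \cite{lipman}. The absolute value $x$ has a center on the special fiber. Let $A$ be the local ring of a closed point in the closure of this center. It is a two-dimensional regular local ring with finite residue field, and it is contained in the valuation ring of $L$. It has parameters $\pi_1, \pi_2$ such that each $a_i$ is a unit of $A$ times a Laurent monomial in $\pi_1$ and $\pi_2$.

At least $n_0^{q^2}$ of these monomials have the same exponents modulo $d$. Set the other variables equal to zero. After scaling the form and the variables, we may assume that we have $n_0^{q^2}$ coefficients $a_i$, all in $A^*$.

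The ring $\bar A = A/pA$ is essentially of finite type over $\FF_p$, hence finite over its subring $\bar A^q$ of $q$th powers. The residue field is perfect, so $\bar A/(\pi_1^q, \pi_2^q)$ is generated over $\bar A^q$ by the $q^2$ monomials $\mu = \pi_1^a \pi_2^b$ with $0 \leq a, b < q$. By Nakayama's lemma these monomials generate $\bar A$. We can therefore write
\[
a_i \equiv \sum_\mu \mu\, a_{i\mu}^q \pmod{pA}, \qquad a_{i\mu} \in A .
\]
Let $y$ be a common zero over $L$ of the $q^2$ diagonal forms $\sum_i a_{i\mu} y_i^e$, normalized by $\max_i |y_i| = 1$. In the valuation ring of $L$,
\[
\sum_i a_i y_i^d \equiv \sum_\mu \mu \Bigl( \sum_i a_{i\mu} y_i^e \Bigr)^q = 0 \pmod{p},
\]
while $\max_i |a_i y_i^d| = 1$. This proves the claim.

\smallskip
Now let $m = 2v_p(d) + 1$, and suppose that $\sum_i a_i y_i^d$ is an anisotropic form in $n_1^m$ variables. Apply the claim to blocks of $n_1$ variables. The restriction of the form to the span of the resulting vectors is an anisotropic diagonal form in $n_1^{m-1}$ variables, and we repeat the process. After $m$ steps we have a non-zero vector $y$ which satisfies~\eqref{e.gain} with $|p|^m < |d|^2$ in place of $|p|$. Let $a_j y_j^d$ be a term of largest absolute value. By Hensel's lemma,
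\[
1 - \frac{\sum_i a_i y_i^d}{a_j y_j^d} = \lambda^d
\]
for some $\lambda \in L^*$. Replacing $y_j$ by $\lambda y_j$ gives a non-trivial zero, a contradiction. Hence $\delta_d(L) < n_1^m$, and this number is bounded in terms of $d$.

Finally, if $x$ is rigid, then $F_x \simeq k'((\pi))$ for a finite extension $k'/\QQ_p$. The argument above, with $A$ the ring of integers of $k'$, bounds $\delta_d(k')$. Sorting the coefficients by their valuations modulo $d$ and applying Hensel's lemma gives $\delta_d(F_x) \leq d\, \delta_d(k')$.
\end{proof}

\begin{proposition} \label{prop.hypersurface}
Let $X \subset \PP^n_F$ be a smooth hypersurface of degree $d$. If $n$ exceeds a bound depending only on $d$, then $X(F)$ is non-empty and dense in $\prod_x X(F_x)$.
\end{proposition}

\begin{proof}
For $n > d$ the variety $X$ is Fano. Since $F$ has characteristic $0$, it is separably rationally connected \cite[V.2]{kollar-book}. By Lemma~\ref{lem.diagonal}, Brauer's theorem applies to all the fields $F_x$ with the same constants. In particular, $X(F_x) \neq \emptyset$ for all $x$ if $n$ is large.

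Let $f$ be an equation of $X$, and let $v, v' \in F_x^{n+1}$ represent two points of $X(F_x)$. We look for a non-zero vector $w$, in a fixed complement to the span of $v$ and $v'$, such that $f(v + \lambda w)$ and $f(v' + \lambda w)$ vanish identically in $\lambda$. This is a system of $2d$ forms in $w$, of degrees between $1$ and $d$, in at least $n - 1$ variables. It has a solution if $n$ is large. Our two points are then joined by a chain of two lines on $X$, so they are $R$-equivalent. Now apply Corollary~\ref{cor.hasse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.forms}]
A diagonal form with non-zero coefficients defines a smooth hypersurface. By Proposition~\ref{prop.hypersurface}, the numbers $\delta_2(F), \dots, \delta_d(F)$ are bounded in terms of $d$ alone. The theorem follows by applying Brauer's theorem to $F$.
\end{proof}

\section{Proof of Theorem~\ref{thm.example}}
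\label{sect.example}

Now $k$ is any complete discretely valued field of characteristic $0$, and $F = k(z)$. The construction plays the primes $2$ and $3$ against each other. Two coprime degrees also occur in the varieties with a zero-cycle of degree one and no rational point found by Florence \cite{florence} and Parimala \cite{parimala}, and in the universally $\CH_0$-trivial complex varieties of \cite{stably}, which are not $\AA^1$-connected. Here we need, in addition, points over all the fields $F_x$.

Let
\[
N_2 = y_0^2 - z y_1^2, \qquad N_3 = w_0^3 + z w_1^3 + z^2 w_2^3 - 3z w_0 w_1 w_2
\]
be the norm forms of $F(\sqrt{z})$ and $F(\sqrt[3]{z})$. Put
\[
f_1(s) = s^2 - s - z/t, \qquad f_2(s) = s^2 - s - t^2/z .
\]
Let $X^{\circ}$ be the hypersurface
\begin{equation} \label{e.example}
t^2 \Bigl( \frac{N_2}{N_2 - t} + \frac{N_3}{N_3 - t} \Bigr) = f_1(s) f_2(s)
\end{equation}
in the open subset of $\AA^6_F$ where $N_2 \neq t$ and $N_3 \neq t$.

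Over any field containing $\sqrt{z}$, a linear change of variables gives $N_2 = y y'$. Equation~\eqref{e.example} becomes $y y' (h - 1) = th$, where $h$ is a non-constant function of $s, w_0, w_1, w_2$. This is linear in $y$, with coprime coefficients. Hence $X^{\circ}$ is geometrically integral, and it is rational over $F(\sqrt{z})$. By resolution of singularities, the smooth locus of $X^{\circ}$ has a smooth projective compactification $X$ on which $s$ extends to a morphism $X \to \PP^1$.

\begin{proof}[Proof of Theorem~\ref{thm.example}]
(a) Over $F(\sqrt[3]{z})$, in suitable linear coordinates, $N_3$ is the product of one variable and a quadratic form in the other two. Equation~\eqref{e.example} can be solved rationally for that variable. So $X$ is rational over $F(\sqrt[3]{z})$ as well as over $F(\sqrt{z})$.

For any field $L \supseteq F$, the variety $X_L$ thus becomes rational over an extension of degree dividing $2$, and over an extension of degree dividing $3$. The kernel and cokernel of $\deg \colon \CH_0(X_L) \to \ZZ$ are therefore killed by both $2$ and $3$, so they vanish.

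\smallskip
(b) Let $x \in \Can$. The product of $z/t$ and $t^2/z$ is $t$, so one of these two functions has absolute value $< 1$ at $x$. By Hensel's lemma the corresponding $f_i$ has a root $s_0 \in F_x$. (If $x$ is rigid, apply Hensel's lemma first in the residue field of $x$, and then in $F_x$.) The polynomial $f_1 f_2$ is separable. Hence the point with $s = s_0$ and all $y_i = w_i = 0$ is a smooth $F_x$-point of $X^{\circ}$.

\smallskip
(c) For $r > 0$, let $\eta_r \in \Can$ be the absolute value given by
\[
\Bigl| \sum_i a_i z^i \Bigr|_r = \max_i |a_i|\, r^i .
\]
Suppose that $r$ is irrational, and put $L = F_{\eta_r}$. The value group of $L$ is then free abelian with basis $|t|$ and $r$.

We claim that no value of $N_2$ or $N_3$ over $L$ has absolute value $|t|$. The non-zero terms among $w_0^3$, $z w_1^3$, $z^2 w_2^3$ have distinct absolute values, and $|3z w_0 w_1 w_2|$ is at most the geometric mean of the three absolute values. So if $N_3 \neq 0$, then $|N_3|$ is the largest of the three, and its $|t|$-exponent is divisible by $3$. In the same way, if $N_2 \neq 0$, then the $|t|$-exponent of $|N_2|$ is even. This proves the claim.

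It follows that $|N_i| \leq |N_i - t|$ for $i = 2, 3$. By~\eqref{e.example},
\begin{equation} \label{e.tube}
|f_1(s) f_2(s)|_r \leq |t|^2
\end{equation}
at every point of $X^{\circ}(L)$. The solutions of~\eqref{e.tube} form a closed and bounded subset of $L$, hence a closed subset of $\PP^1(L)$. The smooth $L$-points of $X^{\circ}$ are dense in $X(L)$. So at every point of $X(L)$ the value of $s$ is finite and satisfies~\eqref{e.tube}.

Now suppose that $P \in X(F)$. Then $s_0 = s(P)$ lies in $F$. The functions $h_i(r) = |f_i(s_0)|_r$ are continuous on $(0, \infty)$. By~\eqref{e.tube} and continuity, $h_1 h_2 \leq |t|^2$ for all $r$. On the other hand,
\[
\max(h_1, h_2) \geq \bigl| z/t - t^2/z \bigr|_r = \max\bigl(r/|t|,\ |t|^2/r\bigr) \geq |t|^{1/2} .
\]
Hence $h_1(r) \neq h_2(r)$ for all $r$.

If $r$ is irrational and $r > |t|$, then $|z/t|_r$ is greater than $1$ and is not a square in the value group. Since $|s_0^2 - s_0|_r$ is either at most $1$ or a square, we get $h_1(r) > 1$, and so $h_1(r) > h_2(r)$. If $r$ is irrational and $r < |t|^2$, the same argument gives $h_2(r) > h_1(r)$. This contradicts the intermediate value theorem.
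\end{proof}

\begin{remark}
Every unramified cohomology class $\beta$ of $X$ comes from the cohomology of $F$. Indeed, $\beta$ becomes constant over $F(\sqrt{z})$ and over $F(\sqrt[3]{z})$, so $2\beta$ and $3\beta$ are constant by corestriction. Thus no reciprocity law for such classes accounts for the absence of rational points on $X$. By Theorem~\ref{thm.main}, $R$-equivalence does.
\end{remark}

\end{document}
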